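\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,times}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\Vol}{\mathrm{Vol}_n}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\proof}{\noindent\textbf{Proof:} }
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{High-dimensional stability of the Brunn-Minkowski inequality without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a stability estimate for the Brunn-Minkowski inequality that applies to arbitrary compact sets and gains strength with the dimension. Let $A,B\subset\RR^n$ be centered, with covariance at most the identity, and suppose that
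$$ \Vol\left(\frac{A+B}{2}\right)\le 5\sqrt{\Vol(A)\Vol(B)}. $$
Then $99\%$ of the uniform measure on $A$ can be transported to that on $B$ with no point moving more than $\log^C n$. The trivial bound has order $\sqrt n$. As a consequence, Kannan-Lov\'asz-Simonovits concentration (up to logarithms, on $99\%$ of the set) and the central limit theorem for convex sets extend to all compact sets with $\Vol(A+A)\le 5\cdot 2^n\,\Vol(A)$.
\end{abstract}

\section{Introduction}

Let $A,B\subset\RR^n$ be compact sets of positive volume. According to the Brunn-Minkowski inequality, the ratio
$$ R(A,B)=\frac{\Vol\left((A+B)/2\right)}{\sqrt{\Vol(A)\Vol(B)}} $$
is at least one. It equals one only when $A$ and $B$ are translates of a single convex set, up to null sets.

\medskip
Stability estimates describe the pairs for which this ratio is close to one. For convex sets they were obtained by Diskant \cite{Di}, Groemer \cite{Gr}, and Figalli, Maggi and Pratelli \cite{FMP}. Barchiesi and Julin \cite{BJ} allow one of the sets to be non-convex. The case of two general sets was treated by Figalli and Jerison \cite{FJ}, and the optimal exponent was found by Figalli, van Hintum and Tiba \cite{FHT}. See Machado and Ramos \cite{MR} for recent work on the functional version. In all of these results the constants depend on $n$, and $R(A,B)-1$ has to be small in terms of the dimension.

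\medskip
Eldan and Klartag \cite{EK} suggested that high dimension should help, so that a hypothesis as weak as $R(A,B)\le 5$ would force the two sets to resemble each other. They confirmed this for convex bodies. When both bodies are centered and one is isotropic, they bound the transportation distance by $Cn^{1/4}\sqrt{\sigma_n}$, where $\sigma_n$ is the thin-shell parameter, and by $C\log n$ in the unconditional case. Much more is now known about convex bodies. Klartag and Lehec \cite{KL3} proved that $\sigma_n\le C$, and the Kannan-Lov\'asz-Simonovits (KLS) conjecture \cite{KLS} has been settled, following work of Song and Zhang; see \cite{BKL} and also \cite{BK}. These arguments rely on exact convexity, for instance through the Bochner formula. A set with $R(A,A)\le 5$, on the other hand, may be full of holes, or consist of many distant components. We are not aware of an earlier estimate for such sets that improves with the dimension.

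\medskip
Here we show that the phenomenon does not require convexity. Write $\mu_A$ for the uniform probability measure on $A$, and $\Cov(\mu)$ for the covariance matrix of a measure $\mu$.

\begin{theorem}\label{main}
Let $n\ge3$, $R\ge 1$ and $0<\eta\le 1/2$. Let $A,B\subset\RR^n$ be compact sets of positive volume, with barycenters at the origin and $\Cov(\mu_A),\Cov(\mu_B)\le\Id$. Assume that
$$ \Vol\left(\frac{A+B}{2}\right)\le R\sqrt{\Vol(A)\Vol(B)}. $$
Then there are random vectors $X$ and $Y$, uniform in $A$ and $B$ respectively, such that
\begin{equation}\label{eq_L}
\PP\left(|X-Y|>L\right)\le\eta,\qquad\text{where}\quad L=(\log n)^{C\log(R/\eta)}
\end{equation}
and $C>0$ is a universal constant.
\end{theorem}

For isotropic sets $\EE|X|^2=\EE|Y|^2=n$. Thus, for fixed $R$ and $\eta$, the error relative to the size of the sets is $n^{-1/2}$ up to logarithmic factors. The estimate remains non-trivial for $R\le n^{c/\log\log n}$.

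\medskip
Two examples explain the form of the theorem. First, let $B$ be the unit ball, and let $A$ be the union of $B$ with $2n$ balls of volume $\eps\Vol(B)$ centered at $\pm e_i/(2\sqrt\eps)$. As $\eps\to0$, the ratio $R(A,B)$ tends to $1+2n2^{-n}$, while the second moments of the two sets differ by about $n/2$. Hence an exceptional set must be allowed. Second, let $B$ be a tiny centered ball and let $A$ consist of its translates by $\pm\sqrt{k/2}\,e_i$ for $i=1,\ldots,k$, where $k\le n$. Then $R(A,B)=\sqrt{2k}$, and the distance between the sets is about $R(A,B)/2$. Hence $L$ must grow at least linearly in $R$, and nothing non-trivial holds once $R$ has order $\sqrt n$.

\medskip
A convex set satisfies $\Vol(A+A)=2^n\Vol(A)$. The next two theorems show that an approximate form of this single identity already yields concentration of measure and Gaussian marginals.

\begin{theorem}\label{conc}
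Let $n,R,\eta$ be as in Theorem \ref{main}. Let $A\subset\RR^n$ be a compact set of positive volume with $\Cov(\mu_A)\le\Id$ and $\Vol(A+A)\le R\,2^n\Vol(A)$. Then there is $A'\subseteq A$ with $\mu_A(A')\ge1-\eta$ such that for every $1$-Lipschitz function $\vphi$, with median $m$ under $\mu_{A'}$,
$$ \mu_{A'}\left(|\vphi-m|\ge u\right)\le Ce^{-u/L}\qquad(u>0). $$
Here $L$ has the form (\ref{eq_L}) and $C>0$ is a universal constant.
\end{theorem}

\begin{theorem}\label{clt}
Let $n\ge C$ and $\eps=n^{-c/\log\log n}$. Let $A\subset\RR^n$ be a compact set of positive volume with $\Vol(A+A)\le\eps^{-1}2^n\Vol(A)$. Then a random vector $Y$, uniform in a suitable invertible linear image of $A$, satisfies
$$ \int_{S^{n-1}}\sup_{u\in\RR}\left|\PP(\langle Y,\theta\rangle\le u)-\Phi(u)\right|d\theta\le C\eps. $$
Here $\Phi$ is the standard Gaussian distribution function, $d\theta$ is the uniform probability measure on the sphere, and $c,C>0$ are universal constants.
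\end{theorem}

Theorem \ref{clt} extends Klartag's central limit theorem \cite{K1} beyond convex sets. For convex $A$, the KLS theorem gives Theorem \ref{conc} with $L=C$. We do not know whether the logarithms can be removed in general, and we make no claim that the sets in Theorem \ref{main} are close to convex.

\medskip
The proof uses Eldan's stochastic localization \cite{E}, in the form given by Lee and Vempala \cite{LV}. It does not use the thin-shell or KLS theorems. We borrow Chen's growth estimate for the covariance \cite{C}, the idea of Klartag and Lehec \cite{KL1} that a slowly moving barycenter improves thin-shell bounds, and a potential of the type introduced by Guan \cite{G}. Without convexity the localized measures are still concentrated, but they satisfy neither a Poincar\'e inequality nor reverse H\"older inequalities. We recover a Poincar\'e inequality by deleting poorly expanding sets as they appear during the process. The Bochner formula is replaced by a coupling argument. The lack of reverse H\"older inequalities is handled by showing that third moments can be large in only a few directions.

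\medskip
Section 2 collects consequences of the Pr\'ekopa-Leindler inequality, and Section 3 describes the deletion procedure. Third moments are estimated in Section 4. Theorem \ref{main} is proven in Section 5, by way of a statement about functions. Theorems \ref{conc} and \ref{clt} are deduced in Section 6.

\medskip
The letters $c,C,C'$ stand for positive universal constants, not necessarily the same at each occurrence. In a hypothesis such as $t\le M^{-CK}$, the constant is understood to be sufficiently large. All sets and functions are Borel. We write $\mu|_G$ for $\mu$ conditioned on $G$, $d(S,S')$ for the distance between two sets, and $\|\cdot\|$, $\|\cdot\|_{HS}$ for the operator and Hilbert-Schmidt norms. Finally,
$$ \ell=3+\log n. $$

\section{Background about the Pr\'ekopa-Leindler inequality and stochastic localization}

Let $t>0$. Three bounded, compactly supported functions $f,g,h:\RR^n\to[0,\infty)$ with positive integrals form a {\it $t$-triple} if
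$$ h\left(\frac{x+y}2\right)\ge e^{t|x-y|^2/8}\sqrt{f(x)g(y)}\qquad(x,y\in\RR^n). $$
The {\it ratio} of the triple is $\int h/\sqrt{\int f\int g}$. It is at least one, by the Pr\'ekopa-Leindler inequality. Write $\mu_f$ for the probability measure with density proportional to $f$. We call a probability measure $\mu$ {\it $(\rho,\eta)$-concentrated} if $\min\{\mu(S),\mu(S')\}\le\eta$ whenever $d(S,S')\ge\rho$. The first lemma follows Maurey \cite{M} and Bobkov and Ledoux \cite{BL}. As usual, $W_2$ is the quadratic transportation distance.

\begin{lemma}\label{PL}
Let $(f,g,h)$ be a $t$-triple of ratio $R$. Then:
\begin{enumerate}
\item[(a)] $\mu_f(S)\mu_g(S')\le R^2e^{-t\,d(S,S')^2/4}$ for all $S,S'\subseteq\RR^n$.
\item[(b)] Any convex combination of $\mu_f$ and $\mu_g$ is $(\rho,4R^2e^{-t\rho^2/64})$-concentrated, for all $\rho>0$.
\item[(c)] $W_2^2(\mu_f,\mu_g)\le 8(\log R)/t$.
\end{enumerate}
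\end{lemma}

\proof For (a), apply the Pr\'ekopa-Leindler inequality to $f1_S$ and $g1_{S'}$. For (b), we may assume that $\kappa=4R^2e^{-t\rho^2/64}<1$. Let $m_f,m_g$ be medians of $\vphi=d(\cdot,S)$ under $\mu_f,\mu_g$. By (a),
$$ |m_f-m_g|<\rho/4,\qquad \mu_g(|\vphi-m_f|\ge\rho/4)\le\kappa,\qquad\mu_f(|\vphi-m_g|\ge\rho/4)\le\kappa. $$
Thus $\{|\vphi-m_f|\ge\rho/2\}$ has mass at most $\kappa$ under both measures. If $d(S,S')\ge\rho$, this set contains $S$ or $S'$. For (c), suppose that $\vphi(x)+\psi(y)\le t|x-y|^2/4$. The Pr\'ekopa-Leindler inequality for $fe^{\vphi}$ and $ge^{\psi}$, followed by Jensen's inequality, gives $\int\vphi\,d\mu_f+\int\psi\,d\mu_g\le2\log R$. Now use Kantorovich duality. \qed

We next recall stochastic localization; see \cite{KL2} for details. For a function $f$ put
$$ f^{s,\theta}(x)=e^{\langle\theta,x\rangle-s|x|^2/2}f(x),\qquad Z_f(s,\theta)=\int f^{s,\theta}. $$
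Let $\mu=\mu_f$ be compactly supported and let $(W_s)$ be a standard Brownian motion in $\RR^n$. The {\it localization} of $\mu$ is the process of probability measures $\mu_s$ with density proportional to $f^{s,\theta_s}$, where
$$ \theta_0=0,\qquad d\theta_s=a_s\,ds+dW_s, $$
and $a_s$ is the barycenter of $\mu_s$. The process $(\theta_s)$ has the law of $(sX+W_s)$, with $X\sim\mu$ independent of $W$. In this realization, $\mu_s$ is the conditional law of $X$ given the path up to time $s$. For locally bounded $\vphi$, It\^o's formula gives
\begin{equation}\label{eq_ito}
d\int\vphi\,d\mu_s=\left\langle\int\vphi(x)(x-a_s)\,d\mu_s(x),\,dW_s\right\rangle.
\end{equation}
In particular $\mu_s(S)$ is a martingale, $da_s=\Cov(\mu_s)\,dW_s$, and
\begin{equation}\label{eq_cov}
d\,\Cov(\mu_s)=\int(x-a_s)^{\otimes2}\langle x-a_s,dW_s\rangle\,d\mu_s(x)-\Cov(\mu_s)^2\,ds.
\end{equation}

The following lemma is a quantitative form of Borell's stochastic proof of the Pr\'ekopa-Leindler inequality \cite{B}. Driving two localizations by one Brownian motion is the parallel coupling of \cite{KL3}.

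\begin{lemma}\label{parallel}
Let $(f,g,h)$ be a $t$-triple of ratio $R$ and let $0<\delta<1$. Run the localizations $\mu_{f,s}$ and $\mu_{g,s}$ of $\mu_f$ and $\mu_g$ with the same Brownian motion. With probability at least $1-\delta$, for every $s\ge0$ there is $v_s\in\RR^n$ with
$$ |v_s|^2\le 8\log(R/\delta)/t, $$
such that the densities of $\mu_{f,s}$ and of the translate of $\mu_{g,s}$ by $-v_s$ are the first two members of a $(t+s)$-triple of ratio at most $R/\delta$.
\end{lemma}

\proof Let $\theta^f,\theta^g$ be the two tilts at time $s$, let $\bar\theta$ be their average, and set $v_s=(\theta^g-\theta^f)/(t+s)$. Completing the square gives
\begin{equation}\label{eq_square}
e^{(t+s)|y-x-v_s|^2/8}\sqrt{f^{s,\theta^f}(x)\,g^{s,\theta^g}(y)}\le e^{(t+s)|v_s|^2/8}\,h^{s,\bar\theta}\left(\frac{x+y}2\right).
\end{equation}
After translation we obtain a $(t+s)$-triple of ratio $R_s=N_se^{(t+s)|v_s|^2/8}$, where
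$$ N_s=Z_h(s,\bar\theta)\Big/\sqrt{Z_f(s,\theta^f)Z_g(s,\theta^g)}. $$
Let $a_f,a_g,a_h$ be the barycenters of the three tilted functions and let $\bar a=(a_f+a_g)/2$. We have $d\log Z_f=\langle a_f,d\theta^f\rangle-|a_f|^2ds/2$, and similarly for $g$ and $h$. Therefore
\begin{equation}\label{eq_N}
d\log N_s=\langle a_h-\bar a,dW_s\rangle-\tfrac12|a_h-\bar a|^2ds-\tfrac18|a_f-a_g|^2ds.
\end{equation}
Hence $N_s\exp(\frac18\int_0^s|a_f-a_g|^2)$ is a positive martingale starting at $R$. With probability at least $1-\delta$ it never exceeds $R/\delta$. By the Cauchy-Schwarz inequality,
$$ \int_0^s|a_f-a_g|^2\ge\frac{|\theta^g-\theta^f|^2}{s}\ge(2t+s)|v_s|^2. $$
On that event, then, $R_se^{t|v_s|^2/8}\le R/\delta$ for all $s$. Since $R_s\ge1$, the lemma follows. \qed

From now on $K\ge K_0$, where $K_0$ is a large universal constant. A probability measure is {\it $(K,t)$-admissible} if it has density $f+g$ for a $t$-triple $(f,g,h)$ with
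$$ \int f\ge e^{-K},\qquad\int g\ge e^{-K},\qquad\int h\le e^K. $$
This property survives increasing $K$, decreasing $t$, and translating. It passes to marginals, by the Pr\'ekopa-Leindler inequality on fibers. If the law of $X$ is $(K,t)$-admissible, then that of $X/a$ is $(K,a^2t)$-admissible.

\medskip
Along the localization of an admissible measure, set
$$ \alpha_s=\frac{Z_f(s,\theta_s)}{Z_{f+g}(s,\theta_s)}=\int\frac{f}{f+g}\,d\mu_s,\qquad\zeta_s=\frac{Z_h(s,\theta_s)}{Z_{f+g}(s,\theta_s)}. $$
The computation leading to (\ref{eq_N}) shows that $\zeta_s$ is a positive martingale. By (\ref{eq_square}) with equal tilts, $(f^{s,\theta_s},g^{s,\theta_s},h^{s,\theta_s})$ is a $(t+s)$-triple. Its ratio is $\zeta_s/\sqrt{\alpha_s(1-\alpha_s)}$.

\begin{lemma}\label{pathwise}
Let $\mu$ be $(K,t)$-admissible. With probability at least $1-e^{-K}$, for all $s\ge0$ the measure $\mu_s$ is $\big(C\sqrt{K/(t+s)},\,e^{-K}\big)$-concentrated.
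\end{lemma}

\proof Failure at time $s$ is an open condition on $\theta_s$ and persists at slightly later times, so the event in question is a Borel property of the path. We may thus take $\theta_s=sX+W_s$. Sample $X$ by first choosing a label $f$ or $g$, with probabilities $\int f$ and $\int g$. The measure $\mu_s$ is a mixture of two tilted components, and their weights $\alpha_s,1-\alpha_s$ are the conditional probabilities of the labels. Outside an event of probability $4e^{-2K}$, the following three statements hold for all $s$.

First, $\zeta_s\le e^{3K}$, by the maximal inequality. Second, the weight of the chosen label exceeds $e^{-2K}$, by optional stopping. Third, the component of the chosen label is $(C\sqrt{K/(t+s)},e^{-2K})$-concentrated. Indeed, given the label, this component is the localization of $\mu_f$ or of $\mu_g$, and Lemmas \ref{parallel} and \ref{PL}(b) apply.

If both weights are at least $e^{-2K}$ at time $s$, then the tilted triple has ratio at most $e^{5K}$ and we use Lemma \ref{PL}(b). Otherwise, the chosen component carries all but $e^{-2K}$ of the mass, and we use the third statement. \qed

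\section{Deriving a Poincar\'e inequality by pruning}

In this section we convert concentration into a Poincar\'e inequality, at all times simultaneously, by deleting a small amount of mass. The deletion rule is the one used to extract expanders from graphs; see, e.g., \cite{SW}. The martingale property allows us to bound the total loss with no union bound over time.

\medskip
We use gradients in the spirit of Haj\l asz \cite{H}. Say that a compactly supported probability measure $\nu$ satisfies $\cP(\rho)$ if
$$ \Var_\nu(u)\le300\int e^2\,d\nu $$
for all locally bounded $u$ and $e\ge0$ such that $|u(x)-u(y)|\le e(x)+e(y)$ whenever $|x-y|\le\rho$. This property passes to translates, to marginals, and to larger $\rho$. Taking $e(x)=\rho|Hx|$, we see that it implies, for any symmetric matrix $H$,
\begin{equation}\label{eq_quad}
\Var_\nu\langle Hx,x\rangle\le300\rho^2\int|Hx|^2\,d\nu.
\end{equation}

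\begin{lemma}\label{cheeger}
Let $\nu$ be carried by finitely many disjoint cells of positive measure and diameter at most $\rho$. For a union of cells $U$, let $\partial U$ be the union of the other cells at distance less than $\rho$ from $U$. If $\nu(\partial U)\ge\nu(U)/2$ whenever $\nu(U)\le1/2$, then $\nu$ satisfies $\cP(3\rho)$.
\end{lemma}

\proof Let $\bar u,\bar e$ be the averages of $u,e$ over cells. Then $|u-\bar u|\le e+\bar e$, and the intervals $[\bar u-\bar e,\bar u+\bar e]$ of neighboring cells intersect. Assume that $0$ is a median of $\bar u$. For $a>0$, the hypothesis applied to $U=\{\bar u-\bar e>a\}$ yields
$$ \tfrac32\,\nu(\bar u-\bar e>a)\le\nu(\bar u+\bar e>a). $$
Integrating against $2a\,da$ gives $\sqrt{3/2}\,\|(\bar u-\bar e)_+\|_2\le\|(\bar u-\bar e)_+\|_2+2\|e\|_2$. Hence $\|\bar u_+\|_2\le10\|e\|_2$. The same holds for $\bar u_-$, so $\|u\|_2\le17\|e\|_2$. \qed

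For the rest of this section, let $0<\eta\le1/100$ and $T\ge0$, and let $\rho:[0,T]\to(0,\infty)$ be continuous and non-increasing. We assume that the localization of $\mu$ satisfies:
\begin{equation}\label{eq_hyp}
\PP\left(\mu_s\text{ is }(\rho(s),\eta^2)\text{-concentrated for all }s\le T\right)\ge1-\eta^2.
\end{equation}
Times $s$ range over $[0,T]$, and a stopping time that has not occurred by time $T$ equals $\infty$.

\medskip
Partition the support of $\mu$, up to a null set, into finitely many cells of positive measure and diameter at most $\rho(T)$. Let $\partial_s$ be the boundary operation of Lemma \ref{cheeger} at distance $\rho(s)$. Start with $G$ equal to the union of all cells. Whenever a non-empty union of cells $U\subseteq G$ satisfies
$$ \mu_s(U)\le\tfrac12\mu_s(G)\qquad\text{and}\qquad\mu_s(G\cap\partial_sU)\le\tfrac12\mu_s(U), $$
delete $U$ from $G$. Sets are deleted one at a time, with ties broken by a fixed ordering, and the procedure halts as soon as $\mu_s(G)\le1-2\eta^2$. There are finitely many deletions, and they occur at stopping times. Let $G_s$ be what remains after the deletions up to and including time $s$. Put
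$$ w_s=\mu_s(G_s),\qquad\nu_s=\mu_s|_{G_s}. $$
Let $\pi_s$ be the product, over these deletions, of the surviving fractions $\mu_r(G\setminus U)/\mu_r(G)$, where $r$ is the time of the deletion.

\begin{proposition}\label{prune}
Assume (\ref{eq_hyp}). There is a stopping time $\tau$ with $\PP(\tau\le T)\le13\eta$, such that for all $s<\tau$ we have $w_s\ge1-\eta$ and $\pi_s\ge1-\eta$, and $\nu_s$ satisfies $\cP(3\rho(s))$.
\end{proposition}

\proof Let $\tau_0$ be the halting time, $p=\PP(\tau_0\le T)$ and $\sigma=\min\{\tau_0,T\}$. Lemma \ref{cheeger} applies to $\nu_s$ for $s<\tau_0$. Let $U_i$ be the deleted sets, $r_i$ their deletion times, and $N_i$ the corresponding sets $G\cap\partial_{r_i}U_i$. Put $S=\bigcup U_i$ and $N=\bigcup N_i$. The $U_i$ are disjoint, so by optional stopping,
$$ \EE\mu_\sigma(N)\le\EE\sum_i\mu_{r_i}(N_i)\le\frac12\,\EE\sum_i\mu_{r_i}(U_i)=\frac12\,\EE\mu_\sigma(S). $$
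If $\tau_0\le T$ then $2\eta^2\le\mu_\sigma(S)\le1/2+\eta^2$, and otherwise $\mu_\sigma(S)\le2\eta^2$. Hence $\EE\mu_\sigma(S)\le2\eta^2+p/2$.

Since $\rho$ is non-increasing, every cell outside $S\cup N$ is at distance at least $\rho(\sigma)$ from $S$. Thus, if $\tau_0\le T$ and the event in (\ref{eq_hyp}) occurs, these cells have total mass at most $\eta^2$, and $\mu_\sigma(N)\ge1/2-2\eta^2$. Consequently
$$ (1/2-2\eta^2)(p-\eta^2)\le\eta^2+p/4. $$
This gives $p\le8\eta^2$ and $\EE\mu_\sigma(S)\le6\eta^2$. Finally, $1-\pi_\sigma\le2\sum_i\mu_{r_i}(U_i)$, so $\PP(\pi_\sigma<1-\eta)\le12\eta$. Let $\tau$ be the earlier of $\tau_0$ and the first time at which $\pi_s<1-\eta$. \qed

\noindent\textbf{Remark.} For $T=0$ the procedure is deterministic. Hence any $(\rho,\eta^2)$-concentrated $\mu$ admits a set $G$ with $\mu(G)\ge1-\eta$ such that $\mu|_G$ satisfies $\cP(3\rho)$.

\medskip
Let $b_s$ and $\Gamma_s$ be the barycenter and covariance of $\nu_s$, and put $d\tilde W_s=d\theta_s-b_s\,ds$. Between deletions, $\nu_s$ obeys (\ref{eq_ito}) and (\ref{eq_cov}) with $\tilde W$ in place of $W$, while $dw_s=w_s\langle b_s-a_s,dW_s\rangle$. The product rule therefore gives
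\begin{equation}\label{eq_rule}
dY_s=\langle u_s,d\tilde W_s\rangle+V_s\,ds\quad\Longrightarrow\quad d(w_sY_s)=w_sV_s\,ds+d(\text{local martingale}).
\end{equation}
In order to control the covariance together with the jumps of the barycenter, define
$$ z_s=\int_0^s\Gamma_r\,d\tilde W_r,\qquad\Sigma_s=\pi_s\int(x-z_s)^{\otimes2}\,d\nu_s(x)=\pi_s\left(\Gamma_s+(b_s-z_s)^{\otimes2}\right). $$
Both $\pi_s$ and $b_s-z_s$ are constant between deletions. At a deletion, the measure $\pi_s\nu_s$ is merely restricted to a subset, so $\Sigma_s$ decreases as a symmetric matrix. In particular $\Sigma_0\le\int x^{\otimes2}d\mu$. For $s<\tau$ we have $\Gamma_s\le2\Sigma_s$ and $|b_s-z_s|^2\le2\|\Sigma_s\|$.

\medskip
Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $\Sigma_s$. Let $\xi_{ijk}$ be the centered third moments of $\nu_s$ in a corresponding orthonormal eigenbasis, and set $\beta_i=\sum_{j,k\ge i}\xi_{ijk}^2$. The next computation is as in \cite{C,G}.

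\begin{lemma}\label{drift}
Let $F\ge0$ be smooth and non-decreasing on $[0,\infty)$, with $F''\le\bar F$ for a non-decreasing $\bar F\ge0$. Then $w_s\Tr F(\Sigma_s)$ has no upward jumps, and for $s<\tau$ its drift is at most
$$ \tfrac32\,w_s\sum_i\bar F(\lambda_i)\beta_i. $$
Moreover, $\beta_i\le C\rho(s)^2\lambda_i^2$ for $s<\tau$.
\end{lemma}

\proof The statement about jumps follows from the monotonicity of $\Tr F$. By (\ref{eq_cov}) and (\ref{eq_rule}), the drift equals $w_s$ times
$$ -\pi_s\Tr\left(F'(\Sigma_s)\Gamma_s^2\right)+\frac{\pi_s^2}2\sum_{i,j,k}\frac{F'(\lambda_i)-F'(\lambda_j)}{\lambda_i-\lambda_j}\,\xi_{ijk}^2, $$
where the quotient means $F''(\lambda_i)$ if $\lambda_i=\lambda_j$. The first term is non-positive. The quotient is at most $\bar F(\lambda_{\min\{i,j,k\}})$, and $\xi$ is symmetric. This gives the bound on the drift.

Next, let $H$ be the matrix $(\xi_{ijk})_{j,k\ge i}$, extended by zeros, and let $X+b_s$ have law $\nu_s$. Then $\EE X_i^2\le2\lambda_i$ and $\EE|HX|^2\le2\lambda_i\beta_i$. By (\ref{eq_quad}),
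$$ \beta_i=\Cov\left(X_i,\langle HX,X\rangle\right)\le C\rho(s)\lambda_i\sqrt{\beta_i}. $$
\qed

Take $F(x)=x^p$ with an integer $p\ge2$. Lemma \ref{drift} shows that
\begin{equation}\label{eq_super}
w_s\,\Tr(\Sigma_s^p)\,\exp\left(-Cp^2\int_0^s\rho^2\right),\ \text{stopped at }\tau,\ \text{is a supermartingale.}
\end{equation}
If $\mu$ is centered with $\Cov(\mu)\le\Id$, it follows that with probability at least $1-\eta$,
\begin{equation}\label{eq_growth}
\|\Sigma_s\|^p\le\frac{2n}\eta\exp\left(Cp^2\int_0^T\rho^2\right)\qquad\text{for all }s<\tau.
\end{equation}
As long as $\|\Sigma_s\|$ is small, the process hardly changes the measure of a given set:

\begin{lemma}\label{test}
Let $\Lambda>0$ satisfy $\Lambda T\le\eta^3$. Let $\tau_\Lambda$ be the earlier of $\tau$ and the first time at which $\|\Sigma_s\|\ge\Lambda$. For any $\vphi:\RR^n\to[0,1]$, with probability at least $1-2\eta$,
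$$ \left|\int\vphi\,d\mu_s-\int\vphi\,d\mu\right|\le4\eta\qquad\text{for all }s<\tau_\Lambda. $$
Furthermore, if $\PP(\tau_\Lambda\le T)\le1/2$, then $\mu$ is $(\rho(T),5\eta)$-concentrated.
\end{lemma}

\proof Before $\tau$, the deletions change $\int\vphi\,d\nu_s$ by a total of at most $-\log\pi_s\le2\eta$. The remaining change is a continuous process $Y_s$ with $Y_0=0$ and $dY_s=\langle u_s,d\tilde W_s\rangle$, where $|u_s|^2\le\|\Gamma_s\|/4\le\Lambda$ for $s<\tau_\Lambda$. By (\ref{eq_rule}), the process $w_sY_s^2$ has drift at most $\Lambda$, and it has no upward jumps. Hence $|Y_s|$ reaches $\eta$ before $\tau_\Lambda$ with probability at most $2\Lambda T/\eta^2\le2\eta$. Passing from $\nu_s$ to $\mu_s$ costs another $\eta$.

For the last assertion, let $\mu(S),\mu(S')>5\eta$. With positive probability, $\mu_T(S)$ and $\mu_T(S')$ exceed $\eta$ while $\mu_T$ is $(\rho(T),\eta^2)$-concentrated. Thus $d(S,S')<\rho(T)$. \qed

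\section{Obtaining bounds for third moments using a coupling argument}

Lemma \ref{drift} bounds squared third moments by about $K/t$. Our aim in this section is to gain a large factor $M$ over this bound, in all but a few directions. We treat quadratic forms of low rank and of high rank separately.

\medskip
Throughout, $M\ge3$. By the {\it standard pruning} we mean the construction of Section 3 with
$$ \eta=e^{-2K},\qquad T=Mt,\qquad\rho(s)^2=CK/(t+s). $$
Note that $\exp(\int_0^T\rho^2)\le M^{C'K}$. For a $(K,t)$-admissible measure, (\ref{eq_hyp}) holds by Lemma \ref{pathwise}, applied with $4K$ in place of $K$.

\begin{lemma}\label{low}
Let $\mu$ be $(K,t)$-admissible in $\RR^k$, with $\Cov(\mu)\le\Id$. Assume that $t\le M^{-CK}$ and $k\le t^{-9}$. Then $\mu$ is $\big(C\sqrt{K/(Mt)},\,e^{-K}\big)$-concentrated.
\end{lemma}

\proof Center $\mu$ and run the standard pruning. By (\ref{eq_growth}) with $p=20$, with probability at least $1-\eta$ we have $\|\Sigma_s\|^{20}\le t^{-9}M^{C'K}<t^{-10}$ for all $s<\tau$. Apply Lemma \ref{test} with $\Lambda=t^{-1/2}$, noting that $\Lambda T=M\sqrt t\le\eta^3$. \qed

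In high dimension we obtain the same gain for the Euclidean norm. As in \cite{EK}, the point is that two pieces of the measure lying on different spheres would have a large Minkowski average.

\begin{lemma}\label{high}
Let $\mu$ be centered and $(K,t)$-admissible in $\RR^k$, with $\Cov(\mu)\le\Id$. Assume that $t\le M^{-CK}$ and $k\ge t^{-2}$. Then
$$ \Var_\mu(|x|^2)\le CK^2\frac{k}{Mt}. $$
\end{lemma}

\proof Put $\omega=\sqrt{k/(Mt)}$, so that $1/t\le\omega\le k\sqrt t$. Let $(f,g,h)$ be the triple of $\mu$, and let $m_f,m_g$ be medians of $|x|$ under $\mu_f,\mu_g$. Fix $u>0$ and $D\ge K$. Let $(S,S')$ be one of the pairs
$$ \left(\{|x|\le m_f\},\{|x|^2\ge m_f^2+u\}\right),\qquad\left(\{|x|\ge m_f\},\{|x|^2\le m_f^2-u\}\right), $$
and suppose that $\mu_g(S')\ge e^{-D}$. We shall bound $u$ from above.

\medskip
\textbf{Step 1:} Localize $\mu_f|_S$. The triple $(f1_S,g,h)$ has ratio at most $e^{3K}$, so Lemmas \ref{parallel} and \ref{PL}(b) justify the standard pruning. Since $\mu_f|_S\le2e^K\mu$, we have $\Sigma_0\le2e^K\Id$. By (\ref{eq_super}) with $p=2$,
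$$ \EE\left[w_s\Tr(\Sigma_s^2)1_{\{s<\tau\}}\right]\le kM^{C'K}\qquad(s\le T). $$
By (\ref{eq_rule}), the drift of $w_s|z_s|^2$ is $w_s\Tr(\Gamma_s^2)\le4w_s\Tr(\Sigma_s^2)$. Hence $\EE[w_T|z_T|^21_{\{T<\tau\}}]\le4TkM^{C'K}$. Also, $|b_T-z_T|^2\le2\sqrt{\Tr(\Sigma_T^2)}$ when $T<\tau$, and $\sqrt k\le kt$. Markov's inequality now shows that with probability at least $1/2$,
\begin{equation}\label{eq_bary}
\tau>T\qquad\text{and}\qquad|b_T|^2\le ktM^{C''K}\le k/M.
\end{equation}

\textbf{Step 2:} Localize $\mu_g|_{S'}$ with the same Brownian motion, and call the resulting measure at time $T$ by the name $\nu'$. The triple $(f1_S,g1_{S'},h)$ has ratio at most $e^{3D}$. Fix an outcome for which both (\ref{eq_bary}) and the conclusion of Lemma \ref{parallel}, with $\delta=1/4$, hold. Restricting the first function to $G_T$ multiplies the ratio by at most $\sqrt2$. By Lemma \ref{PL}(c), there is $v$ with $|v|^2\le CD/t$ such that $\nu'$ is within $W_2$-distance $\eps=C\sqrt{D/(Mt)}$ of the translate of $\nu_T$ by $v$.

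Write $r^2=\int|x|^2d\nu_T$ and $r'^2=\int|x|^2d\nu'$. Then
$$ \left|r'-\sqrt{r^2+\Delta}\right|\le\eps,\qquad\text{where}\quad\Delta=2\langle b_T,v\rangle+|v|^2,\quad|\Delta|\le CD\omega. $$
The measures $\nu_T$ and $\nu'$ are carried by $S$ and $S'$. Thus $|r^2-r'^2|\ge u$ and $\min\{r,r'\}\le m_f$, and therefore
$$ u\le2|\Delta|+2\eps m_f+2\eps^2\le CD\omega\left(1+m_f/\sqrt k\right). $$

\textbf{Step 3:} We have shown that for all $D\ge K$,
\begin{equation}\label{eq_tail}
\mu_g\left(\big||x|^2-m_f^2\big|>CD\omega(1+m_f/\sqrt k)\right)\le2e^{-D}.
\end{equation}
The same holds with $f$ and $g$ exchanged. We may assume that $\int f\ge1/2$, so $m_f^2\le4k$. Taking $D=K$ gives $|m_g^2-m_f^2|\le CK\omega\le k$. Now (\ref{eq_tail}) and its counterpart yield $\mu(||x|^2-m_f^2|>CD\omega)\le2e^{-D}$ for all $D\ge K$. Integrating this tail completes the proof. \qed

For a centered measure $\mu$ and a vector $u$, write $H(u)=\int\langle x,u\rangle\,x^{\otimes2}\,d\mu(x)$.

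\begin{proposition}\label{third}
Let $\mu$ be centered and $(K,t)$-admissible in dimension at most $n$, with $\Cov(\mu)\le\Id$. Assume that $\mu$ satisfies $\cP(1/t)$ and that $t\le M^{-CK}$. Then any orthonormal system contains at most $t^{-6}$ vectors $u$ with
$$ \|H(u)\|_{HS}^2>\frac{CK^2\ell}{Mt}. $$
\end{proposition}

\proof Let $m=\lceil t^{-6}\rceil$ and let $u_1,\ldots,u_m$ be orthonormal. It suffices to find one $i$ with $\|H(u_i)\|_{HS}^2\le CK^2\ell/(Mt)$. Put $k_0=\lceil t^{-2}\rceil$. Let $H_i$ be obtained from $H(u_i)$ by keeping its $k_0$ largest and $k_0$ smallest eigenvalues, and replacing the others by zero.

\medskip
We estimate the remainder as in \cite{E}. Let $k\ge k_0$ and let $P$ be the projection onto the top $k$ eigenvectors of $H(u_i)$. By Lemma \ref{high}, applied to a marginal,
$$ \Tr(PH(u_i))=\Cov_\mu\left(\langle x,u_i\rangle,|Px|^2\right)\le CK\sqrt{k/(Mt)}. $$
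Thus the $k$-th largest eigenvalue is at most $CK/\sqrt{kMt}$. The same applies to $-H(u_i)$. Summing squares,
\begin{equation}\label{eq_rem}
\|H(u_i)-H_i\|_{HS}^2\le CK^2\ell/(Mt).
\end{equation}

We may assume that all $H_i$ are non-zero. Set $\hat H_i=H_i/\|H_i\|_{HS}$, and let $q_i$ be the function $\langle\hat H_ix,x\rangle$ minus its $\mu$-average. Consider the cubic polynomial
$$ Q(x)=\sum_{i=1}^m\langle x,u_i\rangle q_i(x)-\langle y,x\rangle,\qquad y=2\sum_{i=1}^m\hat H_i\Cov(\mu)u_i. $$
Then $|y|\le2m$, $\int\nabla Q\,d\mu=0$ and $\int Q\,d\mu=\sum_i\|H_i\|_{HS}$. The cubic part $Q_3$ of $Q$ is given by a symmetric tensor of Hilbert-Schmidt norm at most $\sqrt m$. Applying (\ref{eq_quad}) to each component of $\nabla Q$, we get $\int|\nabla Q|^2d\mu\le Cm/t^2$. Moreover,
$$ Q(x')-Q(x)=\tfrac12\langle\nabla Q(x)+\nabla Q(x'),x'-x\rangle-\tfrac12Q_3(x'-x). $$
We may thus use $\cP(1/t)$ with $e=|\nabla Q|/t+\sqrt m/t^3$, and obtain
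\begin{equation}\label{eq_varQ}
\Var_\mu(Q)\le Cm/t^6\le Cm^2.
\end{equation}

Let $E$ be spanned by the $u_i$ and by the ranges of the $H_i$. Then $\dim E\le m(2k_0+1)\le t^{-9}$. Apply Lemma \ref{low} and the remark after Proposition \ref{prune} to the marginal of $\mu$ on $E$. This gives a set $G$ with $\mu(G)\ge1/2$, such that the marginal of $\nu=\mu|_G$ on $E$ satisfies $\cP(\rho')$ with $\rho'=C\sqrt{K/(Mt)}\ge1$. Let $b$ be the barycenter of $\nu$. From $\nu\le2\mu$ and (\ref{eq_quad}),
$$ |b|\le\sqrt2,\qquad\Var_\nu(q_i)\le C\rho'^2,\qquad\left|\int q_i\,d\nu\right|\le\sqrt{2\Var_\mu(q_i)}\le C/t. $$
Therefore
\begin{align*}
\int Q\,d\nu&=\sum_i\Cov_\nu(\langle x,u_i\rangle,q_i)+\sum_i\langle b,u_i\rangle\int q_i\,d\nu-\langle y,b\rangle\\
&\le Cm\rho'+C\sqrt m/t+Cm\le C'm\rho'.
\end{align*}
By (\ref{eq_varQ}), the averages of $Q$ under $\mu$ and $\nu$ differ by at most $Cm$. Hence $\|H_i\|_{HS}\le C\rho'$ for some $i$. Together with (\ref{eq_rem}), this proves the proposition. \qed

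\section{Growth of the covariance matrix}

In this section we prove Theorem \ref{main}. We begin by relaxing the restriction on the dimension in Lemma \ref{low}.

\begin{proposition}\label{gain}
Let $\mu$ be $(K,t)$-admissible in $\RR^n$ with $\Cov(\mu)\le\Id$. Let $M\ge3$ and assume that $t\le(MK\ell)^{-CK}$. Then:
\begin{enumerate}
\item[(i)] $\mu$ is $\big(C\sqrt{K/(Mt)},\,e^{-K}\big)$-concentrated.
\item[(ii)] With probability at least $1-e^{-K}$, for every $s\le Mt$ there is a set $G_s$ with $\mu_s(G_s)\ge1-e^{-K}$, such that $\mu_s|_{G_s}$ is $(4K,t)$-admissible and has covariance at most $2t^{-1/2}\Id$.
\end{enumerate}
\end{proposition}

\proof Center $\mu$, run the standard pruning and put $\Lambda=t^{-1/2}$. Then $\Lambda T\le\eta^3$. Let $\sigma$ be the earlier of $\tau_\Lambda$ and the first time at which
\begin{equation}\label{eq_stop}
\min\{\alpha_s,1-\alpha_s\}\le e^{-K}/2\qquad\text{or}\qquad\zeta_s\ge e^{3K}.
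\end{equation}
For $s<\sigma$, the measure $\nu_s$ is $(4K,t)$-admissible: restrict the tilts of $f$ and $g$ to $G_s$, and normalize. We will show that $\PP(\sigma\le T)\le C\eta$. This implies (ii), and it implies (i) by Lemma \ref{test}.

\medskip
Fix $s<\sigma$. Take the marginal of $\nu_s$ on the span of the eigenvectors of $\Sigma_s$ with $\lambda_i\le4$, center it, and shrink it by a factor of $3$. The result is $(4K,t)$-admissible, has covariance at most $\Id$, and satisfies $\cP(1/t)$. Apply Proposition \ref{third} with $MK^2\ell^3$ in place of $M$. Among the indices with $\lambda_i\le4$, all but at most $t^{-6}$ satisfy
\begin{equation}\label{eq_good}
\beta_i\le\frac C{\ell^2Mt}\le\frac{C\rho(s)^2}{\ell^2}.
\end{equation}

Let $\psi(y)=\log(1+e^y)$. It satisfies $\psi'\le\min\{1,\psi\}$ and $\psi\psi''\le\psi'^2$. Define
$$ F(x)=\psi\big(\ell(x-2)\big)^{20},\qquad\bar F(x)=400\,\ell^2\,\big(\psi^{18}\psi'^2\big)\big(\ell(x-2)\big). $$
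Then $F''\le\bar F$, the function $\bar F$ is increasing, and $F(1)\le1/n$. Furthermore,
$$ \bar F\le400\,\ell^2F,\qquad\bar F(x)\le C\ell^{20}\ \ (x\le4),\qquad x^2\bar F(x)\le CF(x)\ \ (x\ge4). $$
Use the first of these bounds for the indices satisfying (\ref{eq_good}). For the remaining indices use the other two bounds, together with $\beta_i\le C\rho(s)^2\lambda_i^2$. By Lemma \ref{drift}, the drift of $w_s\Tr F(\Sigma_s)$ is at most
$$ C\rho(s)^2w_s\left(\Tr F(\Sigma_s)+t^{-6}\ell^{20}\right)\le C\rho(s)^2w_s\left(\Tr F(\Sigma_s)+t^{-7}\right). $$
Hence $w_s(\Tr F(\Sigma_s)+t^{-7})\exp(-C\int_0^s\rho^2)$, stopped at $\sigma$, is a supermartingale with initial value at most $2t^{-7}$. Outside an event of probability $14\eta$, we thus have $\tau>T$ and
$$ \Tr F(\Sigma_s)\le t^{-7}M^{C'K}\le t^{-8}\qquad\text{for all }s\le\min\{\sigma,T\}. $$
Since $F(x)\ge(x-2)_+^{20}$, this gives $\|\Sigma_s\|\le2+t^{-2/5}<\Lambda$. In that case $\sigma\le T$ is possible only if (\ref{eq_stop}) occurs strictly before $\tau_\Lambda$. The first alternative in (\ref{eq_stop}) has probability at most $2\eta$, by Lemma \ref{test} with $\vphi=f/(f+g)$. The second has probability at most $\eta$, by the maximal inequality. \qed

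The covariance bound in (ii) is too weak to be iterated. However, it allows us to prune once more, at a finer scale, and then the covariance barely grows.

\begin{proposition}\label{step}
Let $\mu$ be $(K,t)$-admissible in $\RR^n$, with triple $(f,g,h)$, and assume that $t\,\|\Cov(\mu)\|\le(K\ell)^{-CK}$. Then there is an $\ell t$-triple $(\tilde f,\tilde g,\tilde h)$, with $\{\tilde f>0\}\subseteq\{f>0\}$ and $\{\tilde g>0\}\subseteq\{g>0\}$, such that $\tilde f+\tilde g$ is the density of a probability measure $\tilde\mu$, and
$$ \left|\int\tilde f-\int f\right|\le e^{-K},\qquad\int\tilde h\le(1+e^{-K})\int h,\qquad\|\Cov(\tilde\mu)\|\le(1+K^{-3})\|\Cov(\mu)\|. $$
\end{proposition}

\proof We may assume that $\mu$ is centered and $\|\Cov(\mu)\|=1$. Put $M=K^{10}\ell^2$, $\eta=e^{-2K}$ and $T=(\ell-1)t$. Apply Proposition \ref{gain}(ii) with $5K$ in place of $K$. After shrinking by the factor $(2t^{-1/2})^{1/2}$, each measure $\mu_s|_{G_s}$ that it provides is $(20K,2\sqrt t)$-admissible with covariance at most $\Id$. Apply Proposition \ref{gain}(i) to this measure, and scale back. We conclude that (\ref{eq_hyp}) holds with the constant function
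$$ \rho^2=CK/(Mt). $$

Prune the localization of $\mu$ afresh, with these $\eta$, $T$ and $\rho$. Apply (\ref{eq_growth}) with $p=\lceil K^5\ell\rceil$. With probability at least $1-\eta$, for all $s<\tau$,
$$ \log\|\Sigma_s\|\le\frac{\log(2n/\eta)}p+Cp\rho^2T\le\frac{C'}{K^4}. $$
Now use Lemma \ref{test} with $\Lambda=2$, and recall that $\Gamma_T\le\Sigma_T/\pi_T$. On an event of probability at least $1-16\eta$,
$$ w_T\ge1-\eta,\qquad|\alpha_T-\alpha_0|\le4\eta,\qquad\|\Gamma_T\|\le1+K^{-3}. $$
Since $\EE\zeta_T=\int h$, some outcome in this event has $\zeta_T\le(1-16\eta)^{-1}\int h$. For this outcome, divide the three functions $1_{G_T}f^{T,\theta_T}$, $1_{G_T}g^{T,\theta_T}$ and $h^{T,\theta_T}$ by $w_TZ_{f+g}(T,\theta_T)$. The resulting $(t+T)$-triple has $\tilde\mu=\nu_T$ and satisfies all of the requirements. \qed

Iteration yields the following statement about the Pr\'ekopa-Leindler inequality.

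\begin{theorem}\label{func}
Let $f,g$ be probability densities on $\RR^n$ with $\int x^{\otimes2}f\le a^2\Id$ and $\int x^{\otimes2}g\le a^2\Id$. Suppose that $h((x+y)/2)\ge\sqrt{f(x)g(y)}$ for all $x,y$, and that $\int h\le R$. Then
$$ d\left(\{f>0\},\{g>0\}\right)\le a\,\ell^{C\log(2R)}. $$
\end{theorem}

\proof Denote the distance by $d$, and rescale so that $2a^2=1$. Clearly $d\le2a\sqrt n$, so we may assume that $\log(2R)\le\ell$. Restrict $f$ and $g$ to bounded sets on which they are bounded, so that $\int f=\int g=1/2$, and truncate $h$ accordingly. The probability density $f+g$ has covariance at most $\Id$, and $(f,g,2h)$ is a $t$-triple for all sufficiently small $t$. Set
$$ K=K_0+\log(4R),\qquad K_j=K+\sqrt j,\qquad t_j=(K\ell)^{-C'K}\ell^{-j}\qquad(j\ge0). $$
If $C'$ is large, then $2t_j\le(K_j\ell)^{-CK_j}$ for all $j$, where $C$ is the constant of Proposition \ref{step}. Indeed, for $\sqrt j\le K$ we have $K_j\le2K$. For $\sqrt j>K$ we have $(K_j\ell)^{CK_j}\le\ell^{2C\sqrt j(1+\log(2\sqrt j))}\le\ell^{j+C''}$.

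Choose $J$ so large that $(f,g,2h)$ is a $t_J$-triple. Apply Proposition \ref{step} with parameters $(K_j,t_j)$ for $j=J,J-1,\ldots,1$. Since
$$ \sum_{j\ge1}e^{-K_j}\le2e^{-K},\qquad\sum_{j\ge1}K_j^{-3}\le1/K, $$
at every stage the first two functions have integrals in $[1/4,3/4]$, the third has integral at most $4R$, and the covariance is at most $2\,\Id$. Thus each application is legitimate. We end with a $t_0$-triple of ratio at most $16R$, whose first two functions are carried by sets at distance at least $d$. By Lemma \ref{PL}(a), $d^2\le8\log(16R)/t_0$. The theorem follows, as $K\le C\log(2R)\le C\ell$. \qed

\noindent\textbf{Proof of Theorem \ref{main}:} Let $S\subseteq A$ and $S'\subseteq B$ satisfy $\mu_A(S),\mu_B(S')\ge\eta$. Apply Theorem \ref{func} to the uniform densities on $S$ and $S'$, with
$$ h=1_{(A+B)/2}\big/\sqrt{\Vol(S)\Vol(S')},\qquad\int h\le R/\eta,\qquad a^2=1/\eta. $$
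For a suitable constant in (\ref{eq_L}) we obtain
\begin{equation}\label{eq_dist}
d(S,S')<L.
\end{equation}
It follows that $\mu_A(S)\le\mu_B(\{y:d(y,S)\le L\})+\eta$ for every closed set $S$. By Strassen's theorem \cite{St}, this condition is equivalent to the existence of a coupling with $\PP(|X-Y|>L)\le\eta$. \qed

\noindent\textbf{Remark.} The same argument produces the coupling (\ref{eq_L}) for any densities $f,g$ as in Theorem \ref{func} with $a=1$.

\section{Sets of small doubling}

\textbf{Proof of Theorem \ref{conc}:} We may assume that $A$ is centered and that $\eta\le1/100$. By (\ref{eq_dist}) with $B=A$ and with $\eta^2$ in place of $\eta$, the measure $\mu_A$ is $(\rho/3,\eta^2)$-concentrated for some $\rho$ of the form (\ref{eq_L}). The remark after Proposition \ref{prune} provides $A'\subseteq A$ with $\mu_A(A')\ge1-\eta$ such that $\nu=\mu_{A'}$ satisfies $\cP(\rho)$. For $a\ge m$, apply this property with $u=1_{\{\vphi>a+\rho\}}$ and $e=1_{\{a<\vphi\le a+\rho\}}$. It gives
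$$ \nu(\vphi>a+\rho)\le600\,\nu(a<\vphi\le a+\rho). $$
Hence the upper tail decreases by a fixed factor over each interval of length $\rho$. The same holds for $-\vphi$. \qed

The first example in the introduction shows that the covariance of $A$ may be dictated by a negligible part of $A$. For the central limit theorem we therefore use a different position. For any random vector with a density, there is an invertible linear image $Y$ with
\begin{equation}\label{eq_radial}
\EE\,\frac{Y\otimes Y}{|Y|^2}=\frac1n\,\Id;
\end{equation}
see Tyler \cite{T} and Klartag \cite{K2}.

\medskip
\noindent\textbf{Proof of Theorem \ref{clt}:} Replace $A$ by a linear image for which (\ref{eq_radial}) holds and the median of $|Y|$ is $\sqrt n$. Let $Q=C'\eps^{-3}$ with $C'$ large. We first show that
\begin{equation}\label{eq_crude}
\PP(|Y|>Q\sqrt n)\le\eps.
\end{equation}
Suppose not. Put $S=A\cap\{|y|\le\sqrt n\}$ and $U=A\cap\{|y|>Q\sqrt n\}$, and let $Y_1,Y_2$ be independent and uniform in $U$. If $|Y_1-Y_2|\le Q\sqrt n/2$, then the cosine of the angle between them is at least $1/2$. By (\ref{eq_radial}), this has probability at most $4/(n\eps^2)$. Let $\psi(y)=\langle\gamma,y\rangle/\sqrt n$, where $\gamma$ is a standard Gaussian vector. Then
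$$ \PP\left(|\psi(Y_1)-\psi(Y_2)|\le20\right)\le\delta:=C/Q+4/(n\eps^2). $$
By Markov's inequality we may fix $\gamma$ so that this probability is at most $2\delta$, and so that $S'=S\cap\{|\psi|\le10\}$ has $\mu_A(S')\ge1/4$.

Let $U_i=U\cap\{20i\le\psi<20(i+1)\}$ and $p_i=\mu_U(U_i)$. Then $\sum p_i^2\le2\delta$, so $\sum\sqrt{p_i}\ge(2\delta)^{-1/2}$ by H\"older's inequality. The sets $(S'+U_i)/2$ lie in $(A+A)/2$, and in slabs that cover no point more than twice. By the Brunn-Minkowski inequality,
$$ 2/\eps\ge\sum_i\sqrt{\eps p_i/4}\ge\sqrt{\eps/(8\delta)}. $$
Thus $\delta\ge\eps^3/32$. This is false for large $C'$ and $n$, and (\ref{eq_crude}) is proven.

\medskip
Next, consider two subsets of $A\cap\{|y|\le Q\sqrt n\}$, each of $\mu_A$-measure at least $\eps$. By (\ref{eq_radial}), Theorem \ref{func} applies to their uniform densities, with $a^2=Q^2/\eps$ and $R=\eps^{-2}$. If the constant $c$ in the definition of $\eps$ is small, the two subsets are at distance less than $n^{1/4}$. Applying this to the parts of $A$ on either side of the median, we get
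\begin{equation}\label{eq_shell}
\PP\left(\big||Y|-\sqrt n\big|\ge n^{1/4}\right)\le3\eps.
\end{equation}

We finish with Sudakov's argument \cite{Su}. The vector $Z=\sqrt n\,Y/|Y|$ satisfies $\EE Z\otimes Z=\Id$. Hence, for a $1$-Lipschitz $\vphi:\RR\to\RR$, the function $\theta\mapsto\EE\vphi(\langle Z,\theta\rangle)$ is $1$-Lipschitz, and its variance on the sphere is at most $1/(n-1)$. Its mean is $\int\vphi(\sqrt n\,\theta_1)\,d\theta$, which is within $C/\sqrt n$ of the Gaussian integral of $\vphi$. Apply this to $N=\lceil n^{1/6}\rceil$ piecewise linear approximations of indicators of half-lines, with slopes $O(N)$, placed at equally spaced Gaussian quantiles. The average Kolmogorov distance of $\langle Z,\theta\rangle$ from the Gaussian is then at most $C(1/N+N^2/\sqrt n)\le C'n^{-1/6}$. By (\ref{eq_shell}), replacing $Z$ by $Y$ adds at most $C(\eps+n^{-1/4})$. \qed

\end{document}
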